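\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,mathrsfs,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Cap}{{\rm Cap}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Test}{{\rm Test}}
\newcommand{\TestV}{{\rm TestV}}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Db}{{\rm D}_b}
\newcommand{\Haus}{\mathcal H}
\newcommand{\LC}{L^0_{\Cap}(T\X)}
\newcommand{\hLC}{\widehat L^0_{\Cap}(T\X)}
\newcommand{\QC}{\mathcal{QC}(T\X)}
\newcommand{\hQC}{\widehat{\mathcal{QC}}(T\X)}
\newcommand{\hPr}{\widehat{\rm Pr}}

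\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Quasi-continuity of weakly differentiable vector fields]
{Quasi-continuity of weakly differentiable vector fields on $\sf RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Debin, Gigli and Pasqualetto showed that on an $\RCD(K,\infty)$ space every vector
field in $H^{1,2}_C$, the closure of the test fields, has a quasi-continuous
representative. We prove this for the whole space $W^{1,2}_C$, after a necessary
enlargement of the capacitary tangent module. In finite dimension $H^{1,2}_C$
consists exactly of the fields for which no enlargement is needed, and on
non-collapsed spaces without boundary $H^{1,2}_C=W^{1,2}_C$. The main tool is a
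DiPerna--Lions theorem for vector fields, which also shows that the tangent module
of every $\RCD(K,\infty)$ space has constant dimension.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Gigli's second order calculus on $\RCD(K,\infty)$ spaces \cite{Gig18} comes with two
Sobolev spaces of vector fields. The larger one, $W^{1,2}_C(T\X)$, contains all the
fields whose covariant derivative, defined by integration by parts, is in $L^2$. The
smaller one, $H^{1,2}_C(T\X)$, is the closure of the test fields. Most calculus rules
are proved by approximation and so are known only in the smaller space. This is true
in particular of the fine theory. Debin, Gigli and Pasqualetto \cite{DGP} constructed
a module $\LC$ of vector fields defined up to sets of zero capacity, and proved that
each element of $H^{1,2}_C(T\X)$ has a unique quasi-continuous representative in it.
Their theorem underlies the Gauss--Green formulas and the fine calculus of
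\cite{BPS,BG22,BG23}. To our knowledge it has not been extended to a larger class.

There are two obstacles to an extension. The first is analytic: the Leibniz rule for
$\la v,w\ra$ in \cite{Gig18} requires one factor to be in $H^{1,2}_C(T\X)$, so that for
$v\in W^{1,2}_C(T\X)$ it does not even tell us that $|v|$ is a Sobolev function. The
second is geometric: on $[0,1]$ all elements of $\LC$ vanish at the endpoints, and
the constant field has no quasi-continuous representative among them. In this paper
we remove the first obstacle on every $\RCD(K,\infty)$ space and describe the effect
of the second.

\bigskip

Our results are the following.
\begin{itemize}
\item[o)] Let $b$ be a bounded Sobolev vector field with bounded divergence. We prove
that `$H=W$ in the direction $b$': if $v$ and its weak derivative $\nabla_bv$ are in
$L^2$, then both can be approximated at once by means of test fields. Consequently
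parallel transport along the flow of $b$ exists and is unique (Theorem
\ref{thm:core}). In \cite{CGP} this was obtained, also for time dependent $b$, on
non-collapsed $\RCD(K,N)$ spaces; see \cite{GP} for earlier partial results.

\item[i)] We deduce Kato's inequality $|D|v||\le|\nabla v|$ for every
$v\in W^{1,2}_C(T\X)$ (Theorem \ref{thm:kato}). We also deduce that the tangent module
of an $\RCD(K,\infty)$ space has constant, possibly infinite, dimension (Theorem
\ref{thm:dim}). For $\RCD(K,N)$ spaces with $N<\infty$ this is due to Bru\`e and Semola
\cite{BS}. For $N=\infty$ it was recently proved by Brena and Gennaioli \cite{BGe} when
the space is $n$-rectifiable and $\mm=\Haus^n$.

\item[ii)] Our main result is Theorem \ref{thm:main}: \emph{on any $\RCD(K,\infty)$
space, every $v\in W^{1,2}_C(T\X)$ has a unique quasi-continuous representative}. It
lives in a module $\hLC\supset\LC$ generated by these representatives, and it agrees
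with that of \cite{DGP} when $v\in H^{1,2}_C(T\X)$. We also show that the two notions of
quasi-continuous vector field proposed in \cite{DGP} coincide, which was left open
there (Proposition \ref{prop:qc}).

\item[iii)] If the dimension is finite, the representative of $v$ belongs to the
original module $\LC$ if and only if $v\in H^{1,2}_C(T\X)$ (Theorem \ref{thm:char}). Thus
the enlargement is unavoidable for every field not covered by \cite{DGP}.

\item[iv)] On non-collapsed $\RCD(K,N)$ spaces we prove that
$H^{1,2}_C(T\X)=W^{1,2}_C(T\X)\cap D(\div)$. If there is no boundary, as for
non-collapsed Ricci limits, then $H^{1,2}_C(T\X)=W^{1,2}_C(T\X)$ and the theorem of
\cite{DGP} holds on $W^{1,2}_C(T\X)$ with no change of module (Theorem \ref{thm:nc}).
Limits of manifolds with two-sided Ricci bounds were studied in \cite{Hon}.
\end{itemize}

\bigskip

Item o) is where the main work lies. The scheme is that of DiPerna and Lions
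\cite{DL}, but a commutator estimate for a regularization of \emph{vector fields} would
call for more curvature information than a Ricci bound. We therefore regularize only
functions. If a bounded function $\psi_t$ is transported by the flow, then the
gradient of $\sqrt\eps\,(1-\eps\Delta)^{-1}\psi_t$ is bounded. Using the deformation
identity of Ambrosio and Trevisan \cite{AT}, we show that its covariant derivative
along the flow is bounded in $L^2$, uniformly in $\eps$. If $\psi_t$ oscillates at scale
$\sqrt\eps$ at a given time, these gradients detect every direction at that time. The
error does not tend to zero with $\eps$, but it is local, and Gronwall's lemma can
absorb it.

Items o), i) and ii) need no assumption besides $\RCD(K,\infty)$. We do not know whether
iii) holds in infinite dimension, or whether the first identity in iv) holds on
collapsed spaces. Example \ref{ex} shows that the assumption on the boundary in iv)
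cannot be dropped, but we do not prove that every non-empty boundary forces
$H^{1,2}_C\ne W^{1,2}_C$.

\section{Preliminaries}

\subsection{Calculus on \texorpdfstring{$\RCD(K,\infty)$}{RCD} spaces}
Throughout, $(\X,\sfd,\mm)$ is an $\RCD(K,\infty)$ space with full support. Integrals are
with respect to $\mm$ unless otherwise indicated, $\|\cdot\|_p$ is the norm of $L^p(\mm)$,
and tensors carry the Hilbert--Schmidt norm. We write $\partial_bf:=\la b,\nabla f\ra$.
The facts recalled here are in \cite{AGS,Sav,Gig18}. Put
\[
\mathcal D:=\{f\in D(\Delta)\cap L^\infty:|\nabla f|\in L^\infty\},\qquad
\Test:=\{f\in\mathcal D:\Delta f\in W^{1,2}\},
\]
and $\Test^\infty:=\{f\in\Test:\Delta f\in L^\infty\}$. Let $\TestV$ be the span of the fields
$h\nabla f$ with $h,f\in\Test$. A field $v\in L^2(T\X)$ belongs to $W:=W^{1,2}_C(T\X)$ if there
is an $L^2$ tensor $\nabla v$, with $\nabla v(z,w)=\la\nabla_zv,w\ra$, such that
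\begin{equation}\label{eq:defW}
\int h\,\nabla v(\nabla g,\nabla f)=-\int\la v,\nabla f\ra\div(h\nabla g)+h\Hess f(v,\nabla g)
\qquad\forall f,g,h\in\Test.
\end{equation}
The space $W$ is a separable Hilbert space, and $H:=H^{1,2}_C(T\X)$ is the closure of $\TestV$
in $W$. The gradient maps $D(\Delta)$, with the graph norm, continuously into $H$. For
$f,g\in\mathcal D$ we have $\la\nabla f,\nabla g\ra\in W^{1,2}$, with the usual Leibniz rule. If
$f\in\mathcal D$ and ${\sf h}_t$ is the heat flow, the functions ${\sf h}_tf\in\Test$ converge
to $f$ in $D(\Delta)$ as $t\downarrow0$, and they stay bounded together with their gradients.

We fix a countable $\Q$-vector space $\{f_j\}\subset\Test^\infty$ which is dense in $D(\Delta)$.
As gradients generate the tangent module,
\begin{equation}\label{eq:dense}
\inf\nolimits_j|v-\nabla f_j|=0\quad\mm\text{-a.e.,}\qquad\text{for every }v\in L^2(T\X).
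\end{equation}
By the spectral theorem, a function $u\in L^2$ belongs to $W^{1,2}$ as soon as
\begin{equation}\label{eq:crit}
\Big|\int u\,\Delta g\Big|\le C\|\nabla g\|_2\qquad\forall g\in\Test^\infty.
\end{equation}
The resolvent $R_\eps:=(1-\eps\Delta)^{-1}=\int_0^\infty e^{-s}{\sf h}_{\eps s}\,\d s$ is a
contraction of each $L^p$. The estimate
$\|\nabla{\sf h}_t\psi\|_\infty\le C(K)(1+t^{-1/2})\|\psi\|_\infty$ shows that it maps
$L^2\cap L^\infty$ into $\mathcal D$, with
\begin{equation}\label{eq:lip}
\sqrt\eps\,\|\nabla R_\eps\psi\|_\infty\le C(K)\|\psi\|_\infty\qquad\forall\eps\in(0,1).
\end{equation}
For $b\in W\cap D(\div)$ we put
\[
G_b:=|\nabla b|+|\div b|\in L^2,\qquad Q_b(z,w):=\nabla b(z,w)+\nabla b(w,z)-\la z,w\ra\div b,
\]
so that $|Q_b(z,w)|\le2G_b|z||w|$. The last of the following standard rules is the
deformation identity of \cite{AT}.

\begin{lemma}[Calculus rules]\label{le:calc}\
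\begin{itemize}
\item[i)] If $v\in W$ is bounded and $f\in\mathcal D$, then $\la v,\nabla f\ra\in W^{1,2}$ and
$\d\la v,\nabla f\ra=\nabla v(\cdot,\nabla f)+\Hess f(v,\cdot)$.
\item[ii)] Let $\phi\in\R+(W^{1,2}\cap L^\infty)$ and $v\in W$ satisfy $|\nabla\phi||v|\in L^2$.
Then $\phi v\in W$ and $\nabla(\phi v)=\nabla\phi\otimes v+\phi\nabla v$. If $v\in H$ is bounded,
then $\phi v\in H$.
\item[iii)] If $b\in W\cap D(\div)$ is bounded, $f\in\mathcal D$ and $k\in W^{1,2}$, then
\begin{equation}\label{eq:def}
\int\la\nabla\partial_bf,\nabla k\ra-\Delta f\,\partial_bk=\int Q_b(\nabla f,\nabla k).
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
By bounded approximation, \eqref{eq:defW} holds for $h\in W^{1,2}\cap L^\infty$ and
$f\in\mathcal D$. For i), let $h\uparrow1$ along uniformly Lipschitz cut-off functions and use
\eqref{eq:crit}; then \eqref{eq:defW} identifies the differential. For ii), replace $h$ by
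$h\phi$. Multiplication by a test function preserves $H$, and the last claim of ii) follows
by approximating $\phi$. In iii) we may take $k\in\Test$. Integrate the second term by parts
and use i) twice. The two Hessian terms add up to $\partial_b\la\nabla f,\nabla k\ra$, whose
integral is $-\int\la\nabla f,\nabla k\ra\div b$.
\end{proof}

\subsection{Regular Lagrangian flows}
We call $b$ \emph{admissible} if $b\in W\cap D(\div)$ and $|b|,\div b\in L^\infty$. For instance,
$\nabla g$ is admissible for $g\in\Test^\infty$. By \cite{AT} (see also \cite{CGP}) an admissible
$b$ has a flow $(F_t)_{t\in\R}$ such that $F_0={\rm Id}$, $F_{t+s}=F_t\circ F_s$ $\mm$-a.e.,
$(F_t)_*\mm=\rho_t\mm$ with $|\log\rho_t|\le|t|\,\|\div b\|_\infty$, and
\begin{equation}\label{eq:flow}
z\circ F_s-z=\int_0^s\zeta\circ F_\sigma\,\d\sigma\qquad\forall s\in\R
\end{equation}
whenever $z\in W^{1,2}$ and $\zeta=\partial_bz$. Composition with $F_t$ is a strongly continuous
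group on $L^p$ for $p<\infty$.

We shall use two consequences. First, let $t\mapsto z_t$ be $C^1$ in $L^1$, let
$t\mapsto\zeta_t$ be continuous in $L^1$, and let each pair $(z_t,\zeta_t)$ satisfy
\eqref{eq:flow}. Then
\begin{equation}\label{eq:chain}
\tfrac{\d}{\d t}\,(z_t\circ F_{\pm t})=(\dot z_t\pm\zeta_t)\circ F_{\pm t}\qquad\text{in }L^1.
\end{equation}
Second, for $\psi\in L^2$ the functions $\psi_t:=\psi\circ F_{-t}$ satisfy
\begin{equation}\label{eq:transport}
\frac{\d}{\d t}\int\psi_tk=\int\psi_t\div(kb)\qquad\forall k\in W^{1,2}.
\end{equation}
Indeed, $(\rho_t-1)/t$ is bounded for small $t$, and by \eqref{eq:flow} it converges
weakly$^*$ to $-\div b$. Differentiating $\int\psi_tk=\int\psi\,(k\circ F_t)\rho_{-t}$ gives
\eqref{eq:transport} at $t=0$, and the group property gives it for all $t$.

\subsection{Capacity and quasi-continuous functions}
The capacity $\Cap(E)$ is the infimum of $\|f\|^2_{W^{1,2}}$ among the functions with $f\ge1$
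$\mm$-a.e.\ on a neighbourhood of $E$. Sets of zero capacity are called \emph{polar}, and
`q.e.' means outside a polar set. A function is \emph{quasi-continuous} if its restrictions
to the complements of open sets of arbitrarily small capacity are continuous. The distance
$\sfd_\Cap$ of \cite{DGP} metrizes convergence in capacity on bounded sets.

We need the following facts, see \cite{DGP,BB}. Quasi-continuous functions form an algebra
which is closed for $\sfd_\Cap$. An inequality between two of them which holds $\mm$-a.e.\ on
an open set holds q.e.\ on that set. Each $f\in W^{1,2}$ has a quasi-continuous
representative $\tilde f$, and
\begin{equation}\label{eq:cap}
\Cap\big(\{|\tilde f|>\lambda\}\big)\le\lambda^{-2}\|f\|^2_{W^{1,2}}\qquad\forall\lambda>0.
\end{equation}
The next lemma is a form of the quasi-regularity of the Cheeger energy, cf.\ \cite{Sav}.

\begin{lemma}\label{le:tight}
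Let $B$ be a bounded set, $Z$ a polar set, $(u_j)$ quasi-continuous functions and $\eps>0$.
Then there is a compact set $C\subset\X\setminus Z$ with $\Cap(B\setminus C)<\eps$ on which every
$u_j$ is continuous. In particular, if $u_j\downarrow0$ q.e., then $\sfd_\Cap(u_j,0)\to0$.
\end{lemma}
\begin{proof}
Let $(x_i)$ be dense in $\X$ and let $\eta\ge0$ be Lipschitz, with bounded support and equal to
$1$ on $\bar B$. The functions $g_m:=\eta\,(1\wedge\min_{i\le m}\sfd(\cdot,x_i))$ decrease to $0$
and are bounded in $W^{1,2}$. By Mazur's lemma, for large $m$ the function $g_m$ lies below a
convex combination of $g_1,\dots,g_m$ of small norm. By \eqref{eq:cap} we can thus choose $m_k$
with $\Cap(\{g_{m_k}>2^{-k}\})<\eps2^{-k-1}$ for $k\ge1$. The set
$\bar B\cap\bigcap_k\{g_{m_k}\le2^{-k}\}$ is closed and totally bounded. Remove from it an open
set of capacity less than $\eps/2$ which contains $Z$ and outside which all the $u_j$ are
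continuous. The last claim is Dini's theorem on $C$.
\end{proof}

\section{Main results}

\subsection{The covariant derivative along a flow}
In this subsection $b$ is admissible, $G:=G_b$, and $C$ denotes constants depending only on
$K$.

\begin{definition}[Weak directional derivative]
A field $v\in L^2(T\X)$ belongs to $D(\Db)$ if there is $\Db v\in L^2(T\X)$ such that
\[
\int\la\Db v,w\ra=-\int\la v,\nabla_bw+w\div b\ra\qquad\forall w\in\TestV.
\]
\end{definition}
Taking $w=h\nabla f$ and approximating $f$, we see that for $v\in D(\Db)$
\begin{equation}\label{eq:weak}
\int\la v,\nabla f\ra\div(hb)=-\int h\big(\la\Db v,\nabla f\ra+\Hess f(b,v)\big)
\qquad\forall h\in\Test,\ f\in\mathcal D.
\end{equation}
Let $L:=1-\eps\Delta$, $f\in\mathcal D$ and $k\in D(\Delta)$. Since
$\int f\partial_bk+k\div(fb)=0$, identity \eqref{eq:def} gives
\begin{align}
\int Lf\,\partial_bk+Lk\,\div(fb)&=\eps\int Q_b(\nabla f,\nabla k)-f\Delta k\div b,\label{eq:c1}\\
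\int Lk\,\partial_bf+Lf\,\div(kb)&=\eps\int Q_b(\nabla f,\nabla k)-k\Delta f\div b.\label{eq:c2}
\end{align}
The first formula yields a version of the scalar commutator estimate of \cite{AT}.

\begin{lemma}\label{le:scalar}
Let $z\in L^2$ and $\zeta\in L^1$ satisfy $\int z\div(hb)=-\int h\zeta$ for all $h\in\Test$. Then
\eqref{eq:flow} holds.
\end{lemma}
\begin{proof}
The assumption extends to $h\in\mathcal D$. Let $\phi\in L^2$ with $|\phi|\le1$, and apply
\eqref{eq:c1} to $f=R_\eps\phi$ and $k=R_\eps z$. The left hand side is
$\int\phi\,(\partial_bk-R_\eps\zeta)$. Using \eqref{eq:lip} and taking the supremum over $\phi$,
\[
\|\partial_bR_\eps z-R_\eps\zeta\|_1\le C\|G\|_2\big(\sqrt\eps\,\|\nabla R_\eps z\|_2
+\eps\|\Delta R_\eps z\|_2\big).
\]
This tends to $0$ with $\eps$ by the spectral theorem. Hence $R_\eps z\to z$ in $L^2$ and
$\partial_bR_\eps z\to\zeta$ in $L^1$, and we can pass to the limit in \eqref{eq:flow}.
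\end{proof}

The second formula controls the \emph{gradient} of the commutator. This is the key estimate.

\begin{lemma}[Gradients which follow the flow]\label{le:key}
Let $\psi\in L^2$ with $|\psi|\le1$, let $\eps\in(0,1)$, and put
$f_t:=\sqrt\eps\,R_\eps(\psi\circ F_{-t})$. Then $f_t\in\mathcal D$, $|\nabla f_t|\le C$, and
$t\mapsto f_t$ is continuous in $D(\Delta)$ and $C^1$ in $W^{1,2}$. Moreover
$r_t:=\dot f_t+\partial_bf_t$ belongs to $W^{1,2}$, and for every bounded Lipschitz $\chi$
\begin{equation}\label{eq:key}
\int\chi^2|\nabla r_t|^2\le C\int\chi^2G^2+C\eps\,{\rm Lip}(\chi)^2\|G\|_2^2.
\end{equation}
\end{lemma}
\begin{proof}
The gradient bound is \eqref{eq:lip}. The curve $\psi_t:=\psi\circ F_{-t}$ is continuous in $L^2$
and, by \eqref{eq:transport}, $C^1$ in the dual of $W^{1,2}$. As $R_\eps$ maps these two spaces
continuously to $D(\Delta)$ and $W^{1,2}$ respectively, $f_t$ has the stated regularity. Thus
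$r_t\in W^{1,2}$ by Lemma \ref{le:calc}.

We omit the index $t$. For $k\in D(\Delta)$, \eqref{eq:transport} reads
$\int\dot f\,Lk=\int Lf\div(kb)$. So the left hand side of \eqref{eq:c2} equals $\int r\,Lk$, and
\[
\int\eps^{-1}rk+\la\nabla r,\nabla k\ra=\int Q_b(\nabla f,\nabla k)-k\Delta f\div b.
\]
By density this holds for all $k\in W^{1,2}$. Observe that
$|\Delta f|=\eps^{-1}|f-\sqrt\eps\,\psi_t|\le2\eps^{-1/2}$. With $k=\chi^2r$ we get
\[
\int\chi^2\big(\eps^{-1}r^2+|\nabla r|^2\big)\le
\int2|\chi\nabla r||r\nabla\chi|+C|\chi G|\big(|\chi\nabla r|+|r\nabla\chi|+\eps^{-1/2}|\chi r|\big).
\]
By Young's inequality the left hand side is at most $C\int\chi^2G^2+C\int r^2|\nabla\chi|^2$.
The choice $\chi=1$ gives $\|r\|_2^2\le C\eps\|G\|_2^2$, and \eqref{eq:key} follows.
\end{proof}

\begin{lemma}[Oscillating data]\label{le:osc}
Let $u\in\Test$, $a:=(1+|\nabla u|^2)^{-1}$ and $\theta:=u/\sqrt\eps$. Then
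\[
\big\|\sqrt\eps\,\nabla R_\eps(\sin\theta)-a\cos\theta\,\nabla u\big\|_2\to0
\qquad\text{as }\eps\downarrow0.
\]
\end{lemma}
\begin{proof}
Put $\delta:=\sqrt\eps$. Since $1-a\in W^{1,2}$, the function $g:=\delta a\sin\theta$ is in
$W^{1,2}$, with $\nabla g=a\cos\theta\,\nabla u+\delta\sin\theta\,\nabla a$. Also
\[
\div(a\cos\theta\,\nabla u)=\cos\theta\,\div(a\nabla u)-\delta^{-1}(1-a)\sin\theta,
\qquad\div(a\nabla u)\in L^2.
\]
Hence $e:=g-\delta R_\eps(\sin\theta)$ satisfies
\[
\int ek+\delta^2\la\nabla e,\nabla k\ra=\int-\delta^2k\cos\theta\,\div(a\nabla u)
+\delta^3\sin\theta\,\la\nabla a,\nabla k\ra\qquad\forall k\in W^{1,2}.
\]
Taking $k=e$ we find $\|\nabla e\|_2=O(\delta)$, which proves the claim.
\end{proof}

\begin{proposition}[Uniqueness]\label{prop:uniq}
Let $[0,T]\ni t\mapsto v_t\in D(\Db)$ be $C^1$ in $L^2(T\X)$, with
$\dot v_t+\Db v_t+\frac12v_t\div b=0$ and $v_0=0$. Then $v_t=0$ for all $t$.
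\end{proposition}
\begin{proof}
Fix $\tau\in(0,T]$ and $u\in\Test$, and let $a,\theta$ be as in Lemma \ref{le:osc}. Let
$f^\eps_t,r^\eps_t$ be given by Lemma \ref{le:key} for $\psi:=(\sin\theta)\circ F_\tau$, so that
$f^\eps_\tau=\sqrt\eps\,R_\eps(\sin\theta)$. Put
\[
z_t:=\la v_t,\nabla f^\eps_t\ra,\qquad
\zeta_t:=\la\Db v_t,\nabla f^\eps_t\ra+\Hess f^\eps_t(b,v_t).
\]
In $L^1$ the first curve is $C^1$ and the second is continuous. By \eqref{eq:weak} and Lemma
\ref{le:scalar}, each pair $(z_t,\zeta_t)$ satisfies \eqref{eq:flow}. The equation for $v_t$ and
Lemma \ref{le:calc} i), applied to $b$, give
\[
\dot z_t+\zeta_t=\la v_t,\nabla r^\eps_t\ra-\nabla b(v_t,\nabla f^\eps_t)-\tfrac12z_t\div b.
\]
Since $z_0=0$, \eqref{eq:chain} yields, for every Borel set $E$,
\begin{equation}\label{eq:pre}
\int_E|\la v_\tau,\nabla f^\eps_\tau\ra|\circ F_\tau\,\d\mm\le
\int_0^\tau\!\!\int_E\Big(|v_t|\big(|\nabla r_t^\eps|+CG\big)\Big)\circ F_t\,\d\mm\,\d t.
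\end{equation}
We let $\eps\downarrow0$ along a sequence. By \eqref{eq:key} the functions $|\nabla r^\eps_t|$ are
bounded in $L^2$, uniformly in $\eps$ and $t$. For fixed $t$, any weak limit point $\beta$
satisfies $\int\chi^2\beta^2\le C\int\chi^2G^2$ for all bounded Lipschitz $\chi$, and so
$\beta\le CG$. By the reverse Fatou lemma in $t$, the upper limit of the right hand side of
\eqref{eq:pre} is at most $C\int_0^\tau\int_E(G|v_t|)\circ F_t\,\d\mm\,\d t$.

On the left hand side we use Lemma \ref{le:osc} and the inequality
$|\cos\theta|\ge\frac12(1+\cos2\theta)$. The fields
$\cos2\theta\,\nabla u=\nabla(\frac12\sqrt\eps\sin2\theta)$ are bounded in $L^2$ and are gradients
of functions which tend to $0$ in $L^2$. Hence they converge weakly to $0$, and the lower limit
of the left hand side is at least $\frac12\int_E(a|\la v_\tau,\nabla u\ra|)\circ F_\tau\,\d\mm$.
As $E$ is arbitrary,
\[
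\frac{|\la v_\tau,\nabla u\ra|}{1+|\nabla u|^2}\circ F_\tau\le
C\int_0^\tau(G|v_t|)\circ F_t\,\d t\qquad\mm\text{-a.e.}
\]
By \eqref{eq:dense}, the supremum of the left hand side over $u\in\{f_j\}$ is
$\frac12|v_\tau|\circ F_\tau$. By Fubini's theorem, for $\mm$-a.e.\ $x$ the functions
$y(t):=|v_t|(F_t(x))$ and $g(t):=G(F_t(x))$ are in $L^2(0,T)$ and satisfy
$y(\tau)\le C\int_0^\tau gy$ for a.e.\ $\tau$. Gronwall's lemma gives $y=0$.
\end{proof}

We now use the classical principle that uniqueness for an evolution equation implies
essential self-adjointness, cf.\ \cite{Ber}.

\begin{theorem}[Directional $H=W$ and parallel transport]\label{thm:core}
Let $b$ be admissible.
\begin{itemize}
\item[i)] For every $v\in D(\Db)$ there are $w_n\in\TestV$ with $w_n\to v$ and
$\nabla_bw_n\to\Db v$ in $L^2(T\X)$.
\item[ii)] The operator $\Db$ generates a strongly continuous group $(U_t)_{t\in\R}$ on
$L^2(T\X)$, and
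\[
\la U_tv,U_tw\ra=\la v,w\ra\circ F_t\quad\mm\text{-a.e.}\qquad\forall v,w\in L^2(T\X).
\]
\end{itemize}
\end{theorem}
\begin{proof}
Let $(\cdot,\cdot)$ be the scalar product of $L^2(T\X)$. The operator $S:=\nabla_b+\frac12\div b$,
with domain $\TestV$, is skew-symmetric, and $S^*=-\Db-\frac12\div b$. Call a continuous curve
$(y_t)_{t\ge0}$ a weak solution if $\frac{\d}{\d t}(y_t,w)=(y_t,Sw)$ for all $w\in\TestV$. If
$y_0=0$, then $v_t:=\int_0^ty_s\,\d s$ lies in $D(S^*)$ and $S^*v_t=y_t=\dot v_t$. So $y\equiv0$ by
Proposition \ref{prop:uniq}.

By Phillips' theorem \cite{Phi}, the densely defined dissipative operator $-S$ has an
extension $B$ which generates a contraction semigroup $(V_t)$. For $v\in D(B)$ and
$w\in\TestV$, the function $\lambda\mapsto(B(v+\lambda w),v+\lambda w)$ is affine and
non-positive, hence constant. This means $(Bv,w)=(v,Sw)$, that is $B\subset S^*$. Therefore
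every orbit of $(V_t)$ is a weak solution. For $v\in D(S^*)$ it follows that
\[
y_t:=V_tv-v-\int_0^tV_sS^*v\,\d s
\]
is a weak solution with $y_0=0$. Thus $y\equiv0$, so that $v\in D(B)$. We have shown that
$S^*=B$ is dissipative. Replacing $b$ by $-b$, so is $-S^*$. Hence $S^*$ is skew-symmetric and
$-S^*\subset S^{**}=\bar S$. So $-S^*=\bar S$, which is i).

Being a bounded perturbation of the skew-adjoint operator $\bar S$, the operator $\Db$
generates a group $(U_t)$. By i), for $v\in D(\Db)$ the pair $(|v|^2,2\la\Db v,v\ra)$ satisfies
\eqref{eq:flow}, because this is true for test fields. Then \eqref{eq:chain} shows that
$|U_tv|^2\circ F_{-t}$ does not depend on $t$. Density and polarization give ii).
\end{proof}

\subsection{Kato's inequality and constancy of the dimension}

\begin{theorem}[Kato's inequality in $W^{1,2}_C(T\X)$]\label{thm:kato}
If $v\in W$, then $|v|\in W^{1,2}$ and $|D|v||\le|\nabla v|$ $\mm$-a.e.
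\end{theorem}
\begin{proof}
Let $g\in\Test^\infty$ and $b:=\nabla g$. By \eqref{eq:defW}, $v\in D(\Db)$ and $\Db v=\nabla_bv$.
Take $(w_n)$ as in Theorem \ref{thm:core}. For test fields the statement is known \cite{DGP},
and the Leibniz rule $|w_n|\,\partial_b|w_n|=\la\nabla_bw_n,w_n\ra$ together with locality gives
$|\partial_b|w_n||\le|\nabla_bw_n|$. So a subsequence of $\partial_b|w_n|$ converges weakly in $L^2$
to some $\zeta$ with $|\zeta|\le|\nabla v||\nabla g|$, and
\[
\int|v|\div(h\nabla g)=-\int h\zeta\qquad\text{for every Lipschitz $h$ with bounded support}.
\]
Letting $h\uparrow1$ we get $|\int|v|\Delta g|\le\|\nabla v\|_2\|\nabla g\|_2$. By \eqref{eq:crit},
$|v|\in W^{1,2}$. Then $\zeta=\la\nabla|v|,\nabla g\ra$, and the inequality follows from
\eqref{eq:dense}.
\end{proof}

In particular, by Lemma \ref{le:calc} ii), each $v\in W$ is the limit in $W$ of its
\emph{truncations} $Mv/(M\vee|v|)$ as $M\to\infty$.

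\begin{theorem}[Constancy of the dimension]\label{thm:dim}
There is $n\in\{0,1,\dots,\infty\}$ such that the tangent module has dimension $n$ on the whole
of $\X$.
\end{theorem}
\begin{proof}
Fix $k\in\N$. The set $E$ on which the dimension is at least $k$ is the essential union of the
sets $\{\det(\la v_i,v_j\ra)_{i,j\le k}>0\}$, with $v_1,\dots,v_k\in L^2(T\X)$. By Theorem
\ref{thm:core} ii), $\chi_E\circ F_t=\chi_E$ $\mm$-a.e.\ for the flow of each $b=\nabla g$ with
$g\in\Test^\infty$. Let $\eta$ be Lipschitz with bounded support. Apply \eqref{eq:transport} at
$t=0$ to $\psi=\chi_E\eta$ and to a cut-off function equal to $1$ near the support of $\eta$. We
obtain
\[
\int\chi_E\eta\,\Delta g=-\int\chi_E\la\nabla\eta,\nabla g\ra.
\]
By \eqref{eq:crit}, $\chi_E\eta\in W^{1,2}$, and by locality its gradient is bounded. The
Sobolev-to-Lipschitz property \cite{AGS} shows that it has a continuous representative. As
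$\eta$ is arbitrary, so does $\chi_E$. Since $\X$ is connected, either $E$ or its complement is
negligible.
\end{proof}

\subsection{Quasi-continuity of vector fields in \texorpdfstring{$W^{1,2}_C(T\X)$}{W}}
Thanks to Theorem \ref{thm:kato}, for all $v,w\in W$ the function
$\la v,w\ra=\frac14(|v+w|^2-|v-w|^2)$ has a quasi-continuous representative. This allows us to
extend the construction of \cite{DGP}. We find it convenient to do so fibre by fibre.

Let $\{v_j\}$ be a countable dense $\Q$-vector subspace of $W$ containing all the $\nabla f_j$,
and fix Borel quasi-continuous representatives of the functions $\la v_i,v_j\ra$. For $x$ outside
a polar Borel set $Z$, their values at $x$ define a non-negative symmetric $\Q$-bilinear form on
$\{v_j\}$. Let $\mathscr W_x$ be the real Hilbert space obtained from this form by quotient and
completion, and let $\hat v_j(x)$ be the class of $v_j$. Let $\mathscr T_x\subset\mathscr W_x$ be the
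closure of the set of classes of the $\nabla f_j$. For $x\in Z$ put $\mathscr W_x=\mathscr T_x=\{0\}$.
A section $x\mapsto s(x)\in\mathscr W_x$ is called Borel if all the functions $\la s,\hat v_j\ra$ are
Borel.

\begin{definition}[The enlarged capacitary module]
We denote by $\hLC$ the $L^0(\Cap)$-module of Borel sections, identified when equal q.e., with the
pointwise norm $|s|$ and the distance $\sfd_\Cap(|s-s'|,0)$.
\end{definition}

The distance is complete, since by the Borel--Cantelli lemma a rapidly Cauchy sequence converges
q.e.\ and in capacity on bounded sets. Each section is a uniform limit of \emph{simple} ones,
namely sections equal to $\hat v_j$ on $E_j$ for a Borel partition $(E_j)$. Sending such a section
to $\sum_j\chi_{E_j}v_j$ and passing to uniform limits, we obtain a continuous module morphism
\[
\hPr:\hLC\to L^0(T\X),\qquad|\hPr(s)|=|s|\quad\mm\text{-a.e.}
\]
By Theorem \ref{thm:kato} and \eqref{eq:cap}, for $v\in\{v_j\}$ we have
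\begin{equation}\label{eq:main}
|\hat v|=\widetilde{|v|}\quad\text{q.e.,}\qquad\qquad
\Cap\big(\{|\hat v|>\lambda\}\big)\le\lambda^{-2}\|v\|_W^2\quad\forall\lambda>0.
\end{equation}
Hence $v_j\mapsto\hat v_j$ extends to a continuous additive map $W\ni v\mapsto\hat v\in\hLC$, and
$\hPr(\hat v)=v$. Since $\big|\widetilde{|v|}-\widetilde{|v_j|}\big|\le\widetilde{|v-v_j|}$ q.e.,
\eqref{eq:main} holds for all $v\in W$.

\begin{definition}[Quasi-continuity]
A section $s\in\hLC$ is \emph{quasi-continuous} if $|s-\hat w|$ is a quasi-continuous function for
every $w\in W$. The set of these sections is denoted by $\hQC$.
\end{definition}

Recall that the module $\LC$ of \cite{DGP} is the completion of the space of formal sums
$\sum_n\chi_{E_n}\bar\nabla g_n$, with $g_n\in\Test$ and $(E_n)$ a Borel partition, where
$|\bar\nabla g|=\widetilde{|\nabla g|}$. The space $\QC$ is the closure in it of the span of the
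fields $\tilde h\bar\nabla g$ with $h,g\in\Test$. The rule $\bar\nabla g\mapsto\widehat{\nabla g}$
preserves pointwise norms and identifies $\LC$ with the closed submodule
\[
\big\{s\in\hLC\ :\ s(x)\in\mathscr T_x\text{ for q.e.\ }x\big\},
\]
on which $\hPr$ is the projection of \cite{DGP}. We make this identification from now on.

\begin{theorem}[Quasi-continuous representative in $W^{1,2}_C(T\X)$]\label{thm:main}
Let $(\X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space. For every $v\in W^{1,2}_C(T\X)$ there is a unique
$s\in\hQC$ with $\hPr(s)=v$, namely $s=\hat v$. The map $v\mapsto\hat v$ is linear and continuous,
it satisfies \eqref{eq:main}, and $\widehat{\phi v}=\tilde\phi\,\hat v$ for $\phi,v$ as in Lemma
\ref{le:calc} ii). If $v\in H^{1,2}_C(T\X)$, then $\hat v\in\QC$ is the representative given in
\cite{DGP}.
\end{theorem}
\begin{proof}
For $w\in W$ the function $|\hat v-\hat w|=\widetilde{|v-w|}$ is quasi-continuous, so
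$\hat v\in\hQC$. If $s\in\hQC$ and $\hPr(s)=v$, then $|s-\hat v|$ is quasi-continuous and vanishes
$\mm$-a.e., hence q.e. Thus $s=\hat v$.

By polarization $\la\hat v,\hat w\ra$ is quasi-continuous. Expanding the square we see that
$\tilde\phi\hat v\in\hQC$, and uniqueness gives $\widehat{\phi v}=\tilde\phi\hat v$. For constant
$\phi$ this proves linearity. It also shows that the image of $h\nabla g\in\TestV$ is
$\tilde h\bar\nabla g$. By continuity $\hat v\in\QC$ for $v\in H$, and the last claim follows from
the uniqueness in \cite{DGP}.
\end{proof}

The next result shows that our notion of quasi-continuity extends that of \cite{DGP}. The
equivalence of a) and c) is the equality $\QC=\widetilde{\mathcal{QC}}(T\X)$ asked about there.

\begin{proposition}\label{prop:qc}
The set $\hQC$ is the closure of $\{\hat v:v\in W\}$. For $s\in\LC$ the following are equivalent:
{\rm a)} $s\in\QC$; {\rm b)} $s\in\hQC$; {\rm c)} $|s-\bar\nabla f|$ is quasi-continuous for every
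$f\in\Test$.
\end{proposition}
\begin{proof}
The set $\hQC$ is closed, because the space of quasi-continuous functions is. So it contains the
closure of $\{\hat v:v\in W\}$, and a) $\Rightarrow$ b) $\Rightarrow$ c).

For the converse statements, let $w_j:=v_j$ if $s\in\hQC$, and $w_j:=\nabla f_j$ if $s$ satisfies
c). In both cases the functions $|s-\hat w_j|$ are quasi-continuous and their infimum is $0$ q.e.
Given a bounded set $B$ and $\eps>0$, Lemma \ref{le:tight} provides a compact set $C$ with
$\Cap(B\setminus C)<\eps$ on which these functions are continuous and have infimum $0$. Finitely
many of the relatively open sets $C\cap\{|s-\hat w_j|<\eps\}$ cover $C$. Take a subordinate
partition of unity on $C$, made of Lipschitz functions $\chi_j\ge0$ on $\X$ with bounded support,
and put $w:=\sum_j\chi_jw_j$. Then $|s-\hat w|<\eps$ q.e.\ on $C$. By Lemma \ref{le:calc}, $w\in W$
in the first case, while in the second $w\in H$ and so $\hat w\in\QC$.
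\end{proof}

\subsection{A fine characterization of \texorpdfstring{$H^{1,2}_C(T\X)$}{H}}
The following is an analogue of the classical description of $W^{1,2}_0(\Omega)$ by the vanishing
of quasi-continuous representatives outside $\Omega$, see \cite{BB}. It applies in particular to
all $\RCD(K,N)$ spaces with $N<\infty$.

\begin{theorem}\label{thm:char}
Assume that the dimension $n$ in Theorem \ref{thm:dim} is finite. Then $\dim\mathscr W_x\le n$ q.e.,
and for $v\in W$ the following are equivalent:
\begin{itemize}
\item[i)] $v\in H$;
\item[ii)] $v$ is the projection of an element of $\QC$;
\item[iii)] $\hat v(x)\in\mathscr T_x$ for q.e.\ $x$.
\end{itemize}
\end{theorem}
\begin{proof}
The Gram determinant of any $n+1$ of the $\hat v_j$ is quasi-continuous and vanishes $\mm$-a.e.,
hence q.e. This is the first claim. Theorem \ref{thm:main} and Proposition \ref{prop:qc} give
i) $\Rightarrow$ ii) $\Rightarrow$ iii).

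To prove iii) $\Rightarrow$ i), we may truncate $v$ and multiply it by a cut-off function. So it
suffices to consider the class $\mathcal V$ of bounded fields in $W$ which have bounded support
and satisfy iii). We prove by downward induction on $k=n+1,\dots,1$ that
\[
(P_k)\qquad v\in\mathcal V,\quad\hat v=0\text{ q.e.\ on }\{\dim\mathscr T_x<k\}
\qquad\Longrightarrow\qquad v\in H.
\]
The statement $(P_{n+1})$ is trivial, and $(P_1)$ is what we want. Assume $(P_{k+1})$ and let $v$ be
as in $(P_k)$. Choose $w_1,\dots,w_k$ among the $\nabla f_j$. Let $\Gamma$ be their Gram matrix,
$\Gamma^\sharp$ its adjugate and $\gamma:=\det\Gamma$. By Lemma \ref{le:calc},
\[
w:=\sum\nolimits_{i,l}\Gamma^\sharp_{il}\la v,w_l\ra w_i\in H,\qquad v':=\gamma v-w\in\mathcal V.
\]
Where $\tilde\gamma>0$, the vector $\hat w$ is $\tilde\gamma$ times the orthogonal projection of
$\hat v$ on the span of the $\hat w_i$. Where $\tilde\gamma=0$ it vanishes, since it lies in this
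span and is orthogonal to it. Hence $\widehat{v'}=0$ q.e.\ on $\{\dim\mathscr T_x\le k\}$. By
$(P_{k+1})$ we have $v'\in H$, and so $\gamma v\in H$.

Enumerate the determinants obtained in this way as $(\gamma_m)$, and choose $c_m>0$ such that
$\phi:=\sum_mc_m\gamma_m$ converges in $W^{1,2}$ and in $L^\infty$. Then $\phi\ge0$ and $\phi v\in H$.
Up to a polar set $\{\tilde\phi=0\}=\{\dim\mathscr T_x<k\}$, and $\hat v=0$ there. Hence
$|\hat v|(2-j\tilde\phi)^+\downarrow0$ q.e.\ as $j\to\infty$. Fix $\delta>0$. By Lemma
\ref{le:tight}, the capacity of $\{|\hat v|\ge\delta,\ \tilde\phi\le1/j\}$ tends to $0$. So there are
$0\le e_j\le1$, equal to $1$ $\mm$-a.e.\ on this set, with $e_j\to0$ in $W^{1,2}$. Put
$\theta_\delta:=(1-\delta/|v|)^+$, which is in $W^{1,2}$ by Theorem \ref{thm:kato}. Then
\[
(1-e_j)\theta_\delta v=\frac{(1-e_j)\theta_\delta}{\phi\vee j^{-1}}\;\phi v\in H
\]
by Lemma \ref{le:calc} ii). Letting $j\to\infty$ we get $\theta_\delta v\in H$. Finally, Theorem
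\ref{thm:kato} gives $|\nabla(\theta_\delta v)|\le2|\nabla v|$. Thus $\theta_\delta v\to v$ weakly in
$W$ as $\delta\downarrow0$, and $v\in H$.
\end{proof}

\subsection{Non-collapsed spaces}
In this subsection $(\X,\sfd,\Haus^N)$ is an $\RCD(K,N)$ space with $2\le N<\infty$, and $C$ denotes
constants depending only on $K$ and $N$. We say that $\X$ has \emph{no boundary} if no tangent
cone is a half-space. We use the following known facts, in which $r,s\le1$.
\begin{itemize}
\item[a)] The space is proper, locally doubling and supports a local Poincar\'e inequality. We
have $\mm(B_r(x))\le Cr^N$, and $r^{-N}\mm(B_r(x))$ has a positive limit as $r\downarrow0$ at every
$x$. The tangent module has dimension $N$ and $\Delta f=\tr\Hess f$ on $D(\Delta)$ \cite{DPG,Han}.
Consequently $H\subset D(\div)$, and $\div v=\tr\nabla v$ on $H$.
\item[b)] On $B_r(x)$ we have $\mathbf\Delta(\sfd(x,\cdot)^2/2)\le(N+Cr^2)\mm$ as measures
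\cite{Gig15}. If $\Delta f=c$ is constant on $B_r(x)$, then
$|\nabla f|\le C(\fint_{B_r(x)}|\nabla f|^2)^{1/2}+Cr|c|$ on $B_{3r/4}(x)$ \cite{Jia}. Between
concentric balls with radii $r$ and a fixed multiple of $r$ there are \emph{good cut-off
functions} $\eta$, with $r|\nabla\eta|+r^2|\Delta\eta|\le C$ \cite{MN}. Multiplying such an $f$ by a good
cut-off function, we can regard it as an element of $\mathcal D$ on smaller balls.
\item[c)] The heat kernel satisfies, by \cite{JLZ},
\[
\frac{C^{-1}e^{-\sfd(y,\cdot)^2/3s}}{\mm(B_{\sqrt s}(y))}\le p_s(y,\cdot),\qquad
p_s(y,\cdot)+\sqrt s\,|\nabla p_s(y,\cdot)|\le\frac{Ce^{-\sfd(y,\cdot)^2/5s}}{\mm(B_{\sqrt s}(y))}.
\]
In particular $|\nabla p_s(y,\cdot)|\le Cs^{-1/2}p_{2s}(y,\cdot)$ for $s\le1/2$.
\item[d)] If $f\in W^{1,2}$, then $\fint_{B_r(x)}|f-\tilde f(x)|\to0$ for q.e.\ $x$ \cite{HKST}. Polar
sets are $\Haus^{N-1}$-negligible \cite{BPS}. If $G\in L^2$, then $r^2\fint_{B_r(x)}G^2\to0$ for q.e.\
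$x$: by Vitali's covering lemma this holds outside an $\Haus^{N-2}$-negligible set, which is
polar since $\Cap(B_r(x))\le Cr^{N-2}$.
\item[e)] If $\X$ has no boundary, then $\Haus^{N-1}$-a.e.\ point is regular, i.e.\ has $\R^N$ as its
only tangent cone \cite{DPG}. If $x$ is regular and $\delta>0$, then for all small $r$ there is a
harmonic map $u:B_{4r}(x)\to\R^N$ such that \cite{BPS,BNS}
\[
|\nabla u^i|\le C,\qquad
\fint_{B_{4r}(x)}|\la\nabla u^i,\nabla u^l\ra-\delta_{il}|+r^2|\Hess u^i|^2\le\delta.
\]
\end{itemize}

The first step is to approximate a Sobolev field, at small scales, by the gradient of a harmonic
function.

\begin{lemma}\label{le:harm}
Let $v\in W\cap D(\div)$ with $|v|\le1$, and let $x$ satisfy $r^2\fint_{B_r(x)}G_v^2\to0$. Then for
small $r$ there are harmonic functions $f^r$ on $B_r(x)$ with
$\fint_{B_r(x)}|\nabla f^r-v|^2\to0$ as $r\downarrow0$.
\end{lemma}
\begin{proof}
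All balls are centred at $x$. We begin with the almost cone computation of Cheeger and Colding
\cite{CC}. Put $q:=\sfd(x,\cdot)^2/2$. Let $\varphi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on
$[0,4]$ and to $0$ on $[5,\infty)$. Test the measure $(N+Cr^2)\mm-\mathbf\Delta q$, which is
non-negative on $B_{6r}$, with $\varphi(\sfd(x,\cdot)/r)$, and divide by $r^N$. By a), the result
converges to a multiple of $\int_0^\infty(N\varphi(s)+s\varphi'(s))s^{N-1}\d s=0$. Therefore
$|N\mm-\mathbf\Delta q|(B_{4r})=o(r^N)$.

Let $\rho$ solve $\Delta\rho=N$ on $B_{4r}$ with $\rho-q\in W^{1,2}_0(B_{4r})$. The standard supremum
estimate gives $|\rho-q|\le Cr^2$. Testing $N\mm-\mathbf\Delta q$ with $q-\rho$ we get
$\fint_{B_{4r}}|\nabla(\rho-q)|^2=o(r^2)$. Since $|\nabla q|^2=2q$, the Poincar\'e inequality yields
$\fint_{B_{4r}}\big||\nabla\rho|^2-2\rho\big|=o(r^2)$. By b), $|\nabla\rho|\le Cr$ on $B_{3r}$. Let
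${\sf g}$ be the metric tensor; by a), $|\Hess\rho-{\sf g}|^2=|\Hess\rho|^2-N$. If $\eta$ is a good
cut-off function between $B_r$ and $B_{2r}$, the Bochner inequality with Hessian term
\cite{Gig18} gives
\[
\int\eta\,|\Hess\rho-{\sf g}|^2\le\frac12\int\Delta\eta\,\big(|\nabla\rho|^2-2\rho\big)
+|K|\int\eta|\nabla\rho|^2=o(r^N).
\]

Now put $\phi:=\la v,\nabla\rho\ra$. By Lemma \ref{le:calc},
$|\nabla\phi-v|\le|\Hess\rho-{\sf g}|+CrG_v$ on $B_r$, and so $\fint_{B_r}|\nabla\phi-v|^2\to0$. Let
$f^r$ be harmonic on $B_r$ with $e:=\phi-f^r\in W^{1,2}_0(B_r)$. Then
\[
\int_{B_r}|\nabla e|^2=\int_{B_r}\la\nabla\phi-v,\nabla e\ra-e\div v
\le\big(\|\nabla\phi-v\|_{L^2(B_r)}+Cr\|G_v\|_{L^2(B_r)}\big)\|\nabla e\|_{L^2(B_r)}.
\]
Hence $\fint_{B_r}|\nabla e|^2\to0$, which concludes the proof.
\end{proof}

\begin{proposition}\label{prop:div}
If $v\in W\cap D(\div)$, then $\hat v(x)\in\mathscr T_x$ for q.e.\ $x$.
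\end{proposition}
\begin{proof}
Let $\pi$ be the fibrewise orthogonal projection onto $\mathscr T_x$. It is enough to find
$c=c(K,N)>0$ such that
\begin{equation}\label{eq:angle}
|\pi\hat v|\ge c\,|\hat v|\quad\text{q.e.,}\qquad\text{for every }v\in W\cap D(\div).
\end{equation}
Indeed, we can then apply \eqref{eq:angle} to all the fields $v-\nabla f_j$ and, at q.e.\ $x$, let
$\widehat{\nabla f_j}(x)$ approach $\pi\hat v(x)$. Truncation preserves $W\cap D(\div)$ and multiplies
$\hat v$ by a positive function, so in \eqref{eq:angle} we may assume $|v|\le1$.

Put $G:=G_v$ and $\lambda:=|\hat v|^2$. Call $x$ \emph{good} if $\lambda(x)>0$,
$\fint_{B_r(x)}\big||v|^2-\lambda(x)\big|\to0$ and $r^2\fint_{B_r(x)}G^2\to0$. By d), q.e.\ point of
$\{\lambda>0\}$ is good. Fix a good $x$ and a small $r$, write $B_r=B_r(x)$, and let $f\in\mathcal D$
agree on $B_{r/4}$ with the function $f^r$ of Lemma \ref{le:harm}. Put
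$z:=\la v,\nabla f\ra-\lambda(x)$. By b) and Lemma \ref{le:harm}, with $C_0=C_0(K,N)$,
\begin{equation}\label{eq:fr}
|\nabla f|\le C_0\sqrt{\lambda(x)}\quad\text{on }B_{r/4},\qquad
\omega(x,r):=\fint_{B_{r/4}}|z|+rG\ \longrightarrow\ 0\quad\text{as }r\downarrow0.
\end{equation}
By \eqref{eq:def} with $b=v$, there is a vector field $Y$ with $|Y|\le CG$ such that
$\int\la\nabla z,\nabla k\ra=\int\la Y,\nabla k\ra$ for all $k\in W^{1,2}$ supported in $B_{r/4}$. If
$\eta$ is a good cut-off function between $B_{r/8}$ and $B_{r/5}$, it follows that
\[
\int\la\nabla(\eta z),\nabla k\ra=\int\eta\la Y,\nabla k\ra+k\la Y,\nabla\eta\ra
+z\big(2\la\nabla\eta,\nabla k\ra+k\Delta\eta\big)\qquad\forall k\in W^{1,2}.
\]
Choose $k=p_s(y,\cdot)$ with $y\in B_{r/16}$ and $s\le r^2$. The left hand side is
$-\frac{\d}{\d s}{\sf h}_s(\eta z)(y)$. By c), outside $B_{r/8}$ we have
$k+r|\nabla k|\le C/\mm(B_r)$. Hence
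\[
\big|\tfrac{\d}{\d s}{\sf h}_s(\eta z)(y)\big|\le Cs^{-1/2}{\sf h}_{2s}G(y)+Cr^{-2}\omega(x,r),
\qquad|{\sf h}_{r^2}(\eta z)(y)|\le C\omega(x,r).
\]
Integrating in $s$ we obtain
\[
|z|\le C\omega(x,r)+CJ_r\quad\mm\text{-a.e.\ on }B_{r/16},\qquad
J_r:=\int_0^{r^2}s^{-1/2}\,{\sf h}_{2s}G\,\d s.
\]
Since $\int_0^{r^2}s^{-1/2}e^{-2s\xi}\,\d s\le\min\{2r,C\xi^{-1/2}\}$, the spectral theorem shows that
$J_r\in W^{1,2}$ and that $J_r\to0$ in $W^{1,2}$ as $r\downarrow0$. We pass to quasi-continuous
representatives. As $\nabla f\in H$, we have $\widehat{\nabla f}(y)\in\mathscr T_y$ q.e., and
\eqref{eq:fr} gives
\begin{equation}\label{eq:pt}
\lambda(x)\le C_0\sqrt{\lambda(x)}\,|\pi\hat v|(y)+C\omega(x,r)+C\tilde J_r(y)
\qquad\text{for q.e.\ }y\in B_{r/16}(x).
\end{equation}

Suppose that \eqref{eq:angle} fails for $c:=1/(4C_0)$. Then there are $\lambda_0>0$ and a non-polar
set $E$ of good points on which $|\pi\hat v|<c|\hat v|$ and $\lambda_0\le\lambda<2\lambda_0$. Let $E_r$
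be the set of $x\in E$ for which \eqref{eq:pt} is available and $C\omega(x,r)\le\lambda_0/4$. Each
point of $E$ lies in $E_r$ for all small $r$. For $x,y\in E$ the first term on the right of
\eqref{eq:pt} is at most $\lambda_0/2$. Covering $E_r$ by countably many balls $B_{r/16}(x)$ with
$x\in E_r$, we find $C\tilde J_r\ge\lambda_0/4$ q.e.\ on $E_r$. But by \eqref{eq:cap},
$\tilde J_{r_k}\to0$ q.e.\ for some $r_k\downarrow0$. So $E$ is polar, a contradiction.
\end{proof}

The next lemma uses the maximal function argument of \cite{BPS,BNS}.

\begin{lemma}\label{le:deg}
If $\X$ has no boundary, then the set $\Sigma:=\{x:\dim\mathscr T_x<N\}$ is $\Haus^{N-1}$-negligible.
\end{lemma}
\begin{proof}
Let $x$ be regular, and take $\delta,r,u$ as in e). Localize $u$ so that its components are in
$\mathcal D$ and are unchanged on $B_{3r}(x)$. Put $\Gamma:=(\la\nabla u^i,\nabla u^l\ra)_{i,l}$, so that
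$|\nabla\Gamma|\le C|\Hess u|$ on $B_{3r}(x)$. Let $A$ be the set of $y\in B_r(x)$ such that
\[
s\fint_{B_s(y)}|\Hess u|^2\le\frac{\sqrt\delta}{r}\qquad\forall s\le2r.
\]
The Poincar\'e inequality on the balls $B_{2^{-j}r}(y)$, together with d), gives
$|\tilde\Gamma(y)-{\rm Id}|\le C\delta^{1/4}$ for q.e.\ $y\in A$. If $\delta$ is small, $A\cap\Sigma$ is
therefore polar, and hence $\Haus^{N-1}$-negligible. By Vitali's covering lemma,
\[
\Haus^{N-1}_\infty\big(B_r(x)\setminus A\big)\le\frac{C_xr}{\sqrt\delta}\int_{B_{3r}(x)}|\Hess u|^2
\le C_x\sqrt\delta\,r^{N-1},
\]
where $C_x$ is independent of $r$ and $\delta$. Thus $r^{1-N}\Haus^{N-1}_\infty(\Sigma\cap B_r(x))\to0$
at every regular point. On the other hand, the upper limit of this quantity is positive at
$\Haus^{N-1}$-a.e.\ point of $\Sigma$ \cite[2.10.19]{Fed}. We conclude by e).
\end{proof}

\begin{theorem}[$H=W$ on non-collapsed spaces]\label{thm:nc}
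Let $(\X,\sfd,\Haus^N)$ be an $\RCD(K,N)$ space, $N\ge2$. Then
\[
H^{1,2}_C(T\X)=W^{1,2}_C(T\X)\cap D(\div).
\]
If $\X$ has no boundary, then $H^{1,2}_C(T\X)=W^{1,2}_C(T\X)$ and $\hLC=\LC$. In this case every
$v\in W^{1,2}_C(T\X)$ has a unique representative in $\QC$.
\end{theorem}
\begin{proof}
The first identity follows from a), Proposition \ref{prop:div} and Theorem \ref{thm:char}. Assume
that there is no boundary. Since bounded fields are dense in $W$, it suffices to show that every
bounded $v\in W$ is in $D(\div)$.

Fix a Lipschitz function $\phi$ with compact support, and $\eps>0$. There is an open set $O$ with
$\Cap(O)<\eps$ outside which all the $N\times N$ Gram determinants of the fields
$\widehat{\nabla f_j}$ are continuous. Then $({\rm supp}\,\phi\cap\Sigma)\setminus O$ is compact, and
it is $\Haus^{N-1}$-negligible by Lemma \ref{le:deg}. Covering it by finitely many small balls, we
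find a compactly supported Lipschitz function $0\le\eta\le1$, equal to $1$ on this set, with
$\|\eta\|_1+\|\nabla\eta\|_1<\eps$. Take also $0\le e\le1$ with $e=1$ $\mm$-a.e.\ on $O$ and
$\|e\|^2_{W^{1,2}}<\eps$. Then
\[
w:=(1-e)(1-\eta)\,\phi v\in W
\]
satisfies $\hat w=0$ q.e.\ on $\Sigma$. At q.e.\ point outside $\Sigma$ we have
$\mathscr T_x=\mathscr W_x$, by dimension. So $w\in H$ by Theorem \ref{thm:char}. As $w$ has compact
support, a) gives $\int\tr\nabla w=\int\div w=0$. Letting $\eps\downarrow0$ we obtain
\[
\int\la v,\nabla\phi\ra+\phi\tr\nabla v=0.
\]
Hence $v\in D(\div)$, and $H=W$. In particular $\hat v_j(x)\in\mathscr T_x$ q.e.\ for every $j$, so the
two modules coincide. The last claim follows from Theorem \ref{thm:main} and Proposition
\ref{prop:qc}.
\end{proof}

We end by returning to the example considered in \cite{DGP}.

\begin{example}[The segment]\label{ex}{\rm
Let $\X=[0,1]$, where only the empty set is polar. A function $f$ belongs to $D(\Delta)$ exactly
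when $f'\in W^{1,2}_0(0,1)$. Hence no boundary terms appear in \eqref{eq:defW}, and
\[
W^{1,2}_C(T\X)=W^{1,2}(0,1),\qquad H^{1,2}_C(T\X)=W^{1,2}_0(0,1).
\]
The fibre $\mathscr W_x$ is $\R$ at every point, whereas $\mathscr T_0=\mathscr T_1=\{0\}$. So the drop of
dimension of $\LC$ at the endpoints, observed in \cite{DGP}, does not occur for $\hLC$. Theorem
\ref{thm:main} reduces to the continuity of Sobolev functions on the closed segment, and Theorem
\ref{thm:char} to the description of $W^{1,2}_0(0,1)$ by boundary values.

Similarly, on the product of $[0,1]$ with a flat $(N-1)$-torus, the unit field along the first
factor is in $W^{1,2}_C(T\X)$ but not in $D(\div)$. Thus in every dimension the second part of
Theorem \ref{thm:nc} fails if a boundary is allowed. \hfill$\blacksquare$}
\end{example}

\end{document}
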